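# The isomorphism problem for lattices of arithmetical sentences and degrees of provability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly when two theories have isomorphic lattices of $\Sigma_1$ sentences, and we show that every such isomorphism is the identity on a cone. In particular, the lattices of PA and ZF are not isomorphic. In contrast, the lattices of $\Sigma_n$ sentences for $n\ge2$ are all computably isomorphic. These results answer questions of H. Friedman, and Shafer's isomorphism questions for the degrees of relative provability and the honest $\alpha$-elementary degrees.

## 1. Introduction

Let $T$ be a consistent c.e. extension of elementary arithmetic EA. (We identify ZF, assumed consistent, with its arithmetical consequences.) Write $\Sigma_n/T$ for the lattice of $\Sigma_n$ sentences modulo provable equivalence in $T$, ordered by implication.

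**Previous results.** Pour-El and Kripke [PK] proved that the full Lindenbaum algebras of all these theories are computably isomorphic. Shavrukov [Sh1] proved that the algebras of PA and ZF become non-isomorphic when the provability operator is added.

Friedman [F] asked in 1998 whether the lattices $\Sigma_n/\mathrm{PA}$ are isomorphic to one another, have nontrivial automorphisms, have decidable theories, and are isomorphic to their upper cones. Shavrukov [Sh2] showed that their theories are not even arithmetical. It is also known that the $\forall\exists$ theory of $\Sigma_1/\mathrm{PA}$ is decidable [LS], and that the lattices are uniformly dense [SV] and locally universal as preorders [AS]. The only distinction between them that I know from earlier work is the classical one: the top of $\Sigma_n/T$ is join-irreducible exactly when $n=1$ and $T$ is $\Sigma_1$-sound.

Cai's degrees of relative provability $\mathcal P_T$ [C] are the true $\Pi_2$ sentences modulo $T$, with stronger sentences higher. Let $T^+$ be $T$ plus all true $\Pi_1$ sentences. Let $\mathcal H_\alpha$, for $\alpha=\omega^\beta\le\varepsilon_0$ with $\beta>0$, be the honest $\alpha$-elementary degrees [KSW]. Kristiansen [K] proved $\mathcal P_{\mathrm{PA}^+}\cong\mathcal H_{\varepsilon_0}$. Shafer [Sf] asked whether the $\mathcal P_{T^+}$ are isomorphic for the fragments $T\supseteq I\Sigma_1$ of PA, and whether the $\mathcal H_\alpha$ are isomorphic.

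**New results.**

**Theorem A.** *For consistent c.e. extensions $T,T'$ of EA, the following are equivalent.*

1. *$\Sigma_1/T$ and $\Sigma_1/T'$ are isomorphic.*
2. *They are computably isomorphic.*
3. *For some true $\Pi_1$ sentence $\pi$, the possibly inconsistent theories $T+\pi$ and $T'+\pi$ prove the same Boolean combinations of $\Sigma_1$ sentences.*

*Moreover, every isomorphism $\Phi$ is the identity on a cone: there is a true $\Pi_1$ sentence $\pi$ such that $T'+\pi\vdash\Phi(\sigma)\leftrightarrow\sigma$ for all $\Sigma_1$ sentences $\sigma$.*

The last assertion is analogous to the Nerode–Shore theorem for the Turing degrees [NS]. Any two $\Sigma_1$-unsound theories satisfy (3), because they refute a common true $\pi$. Call their common lattice $\mathbb L$.

**Theorem B.** *If $n\ge2$ and $T$ is a consistent c.e. extension of $I\Sigma_{n-1}$, then $\Sigma_n/T$ is computably isomorphic to $\mathbb L$.*

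**Corollary C.**

1. *The $\Sigma_1$ lattices of $\mathrm{EA},I\Sigma_1,I\Sigma_2,\dots,\mathrm{PA},\mathrm{ZF}$ are pairwise non-isomorphic.*
2. *Each lattice in Theorems A and B has a nontrivial automorphism and is isomorphic to each of its cones $[a,1]$ with $a<1$. Its intervals $[a,b]$ with $a<b<1$ are isomorphic to $\mathbb L$.*

Together these answer Friedman's other three questions.

**Theorem D.**

1. *For $T=I\Sigma_1,I\Sigma_2,\dots,\mathrm{PA}$, the lattices $\mathcal P_{T^+}$ are pairwise non-isomorphic. So are the lattices $\mathcal P_T$.*
2. *The lattices $\mathcal H_\alpha$ with $\alpha\ge\omega^2$ are pairwise non-isomorphic.*
3. *All intervals $[a,b]$ with $a<b$, in all these $\mathcal P_{T^+}$ and $\mathcal H_\alpha$, are isomorphic to one another. Each of these lattices is isomorphic to all its upper cones and has a nontrivial automorphism. Every automorphism fixes some cone pointwise.*

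Finally, short separate arguments settle two questions about the honest elementary degrees $\mathcal H=\mathcal H_\omega$. Shafer [Sf] proved (1) below for $\mathbf b\gg\mathbf 0$ and asked about the general case. Part (2) answers the density question going back to Meyer and Ritchie [MR], as stated in [Sf].

**Theorem E.** *(1) For every $\mathbf b>\mathbf 0$ in $\mathcal H$, some $\mathbf a$ with $\mathbf 0<\mathbf a<\mathbf b$ does not cup to $\mathbf b$. (2) The relation $\ll$ on $\mathcal H$ is not dense.*

I do not decide whether the non-isomorphic lattices above are elementarily equivalent, and Theorem D does not cover $\mathcal H_\omega$.

## 2. Conventions

We prove Theorem A relative to an oracle, as required for Theorem D.

**Theories.** The language is that of arithmetic with exponentiation and finitely many extra unary predicates $G$, possibly none. Each has a fixed intended interpretation. "True" refers to the standard model so expanded. "Computable" and "c.e." are relative to the intended interpretations.

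Let $\mathsf E$ be EA with bounded induction for the whole language, plus all true sentences $G(\bar n)$ and $\neg G(\bar n)$. A *theory* is a consistent c.e. extension of $\mathsf E$. A *$\Sigma$-sentence* has the form $\exists x\,\theta$ with $\theta$ bounded, and a *$\Pi$-sentence* is the negation of one. Every true $\Sigma$-sentence is provable in $\mathsf E$. A theory is *sound* if it proves no false $\Sigma$-sentence.

Write $L(T)$ for the lattice of $\Sigma$-sentences modulo $T$. Write $T\approx T'$ for condition (3) of Theorem A, with $\Sigma,\Pi$ in place of $\Sigma_1,\Pi_1$.

**Time.** Let $\sigma_i$ say that the $i$th machine, with the extra predicates as oracles, halts. Every $\Sigma$-sentence is $\mathsf E$-equivalent to an effectively found $\sigma_i$, and we identify sentences with such indices. Put
$$A_t=\{i<t:\text{machine } i \text{ halts within } t \text{ steps}\}.$$
A sentence is *witnessed* when it enters $A_t$. These notions make sense in every model of $\mathsf E$. Given finitely many standard indices, $A_t$ records their truth values in the model for all sufficiently large $t$ in the model.

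**Lists.** To *list* a c.e. set is to enumerate it, padding with trivial members, so that the $r$th entry is computed in time elementary in $r$. Every model computes the standard entries correctly. We never assume that the nonstandard entries are correct. By the recursion theorem, a sentence or a computable sequence of sentences may refer to its own index and to lists defined from that index.

**The dual space.** Let $X=X(T)\subseteq2^\omega$ consist of the sets $\{i\in\omega:M\models\sigma_i\}$ for $M\models T$, ordered by inclusion. For PA this is the E-tree of [JE]. By compactness, $X$ is effectively closed and its points are the prime filters of $L(T)$.

We identify $a\in L(T)$ with the clopen, upward closed set of points satisfying it. For $a\ne\emptyset$ we then have $X(T+a)=a$ and $L(T+a)=[0,a]$. A lattice isomorphism induces a homeomorphism of the spaces that is also an order isomorphism. We denote both maps by the same letter. We often use the fact that emptiness of effectively closed sets is c.e.

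List the propositional formulas valid on $X$. A finite set is *$r$-consistent* if, as a truth assignment, it satisfies the first $r$ of them. In any model:

> $(*)$ If $A$ is $r$-consistent for a nonstandard $r$, then $A\cap\omega\in X$.

Let $\Delta(T)$ be the Boolean algebra of complemented elements of $L(T)$. It is c.e., complements can be found by search, and its members are closed both upward and downward. A subset of $X$ is *full* if it meets every nonempty member of $\Delta(T)$.

## 3. Building isomorphisms

Each theory will simulate the sentences of the other by playing a finite game. If either player could win outright, that player's theory would be inconsistent. The games are therefore draws, and drawing strategies yield the isomorphism.

Fix a *level* $s$ and a *base* $P\subseteq[0,s)$. A *position* is a pair $(A,B)$ of sets between $P$ and $[0,s)$. Let $W$ be a set of positions. A *II-table into $W$* assigns a set $B(h)$ to each nonempty sequence $h=(A^0\subsetneq\dots\subsetneq A^m)$ of sets between $P$ and $[0,s)$, so that

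- $(A^m,B(h))\in W$, and
- $B(h)\subseteq B(h')$ whenever $h'$ extends $h$.

Define *I-tables* by exchanging the coordinates.

**Lemma 1** (provable in EA). *There is a II-table into $W$ or a I-table into the complement of $W$.*

*Proof.* Consider the following finite game, starting at $(P,P)$. At a position in $W$, player I must enlarge $A$ so as to leave $W$. At a position outside $W$, player II must enlarge $B$ so as to enter $W$. A player who cannot move loses.

Suppose II has a winning strategy. Let $V$ be the set of positions in $W$ from which II wins. Then $V$ contains some $(P,B)$.

If $(A,B)\in V$ and $A'\supseteq A$, then $(A',B')\in V$ for some $B'\supseteq B$. Indeed, if $(A',B)\notin W$, it is a legal move for I, and II has a winning reply. If $(A',B)\in W$, every move from it is also a move from $(A,B)$, so $(A',B)\in V$.

We can therefore build a II-table into $V$ by recursion on $h$. The case where I wins is symmetric. All objects involved have codes elementarily bounded in $s$, so the proof goes through in EA. ∎

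**Proposition 2.** *If $T\approx T'$, then $L(T)$ and $L(T')$ are computably isomorphic.*

*Proof.* Let $\pi$ witness $T\approx T'$. We define computable sequences of $\Sigma$-sentences $\xi_i$ and $\eta_i$ by the recursion theorem.

For a propositional formula $\varphi$ in variables $x_i,y_i$, let $\varphi(\sigma,\eta)$ result from substituting $\sigma_i$ for $x_i$ and $\eta_i$ for $y_i$. Define $\varphi(\xi,\sigma)$ similarly. Form a list $\varphi_0,\varphi_1,\dots$ in which

- the even entries list the $\varphi$ with $T\vdash\varphi(\sigma,\eta)$;
- the odd entries list the $\varphi$ with $T'\vdash\varphi(\xi,\sigma)$;
- $\varphi_k$ uses only variables with index at most $k$.

A position $(A,B)$ of level $s$ makes $x_i$ true iff $i\in A$, and $y_i$ true iff $i\in B$. Call it *even* or *odd* according to the parity of the least $k<s$ for which $\varphi_k$ is false. If there is no such $k$, it is neither.

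At level $s$ use the base $A_s$. Call $s$ *calm* if

- $\neg\pi$ is not witnessed by time $s$,
- there is no II-table of level $s$ into the even positions, and
- there is no I-table of level $s$ into the odd positions.

Calmness is elementary in the oracles, and $0$ is calm. By Lemma 1, at a calm level there are both a II-table into the non-odd positions and a I-table into the non-even positions.

To *run* a table of level $s$ is to feed it, at each time $t\ge s$, the sequence of distinct sets among $A_u\cap[0,s)$ for $s\le u\le t$. Let $\eta_j$ say that one of the following holds.

- (a) $j\in A_s$ for some $s$ such that all levels up to and including $s$ are calm.
- (b) There is a first non-calm level $s$, and $j$ eventually appears in the output when the following table is run: the least II-table of level $s$ into the even positions if there is one, and otherwise the least II-table of level $s-1$ into the non-odd positions.

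Define $\xi_j$ symmetrically, exchanging I with II and even with odd. If a first non-calm level $s$ exists, clause (a) is redundant, since either table's outputs contain $A_{s-1}$.

*Claim 1. Every standard level is calm.*

Suppose $s$ is the first that is not. Since $\pi$ is true, one of the two forbidden tables exists, say a II-table into the even positions. In a model of $T$, the $\eta_j$ are obtained by running such a table. The truth values of $\sigma_i,\eta_i$ for $i<s$ therefore form an even position. So $\varphi_k(\sigma,\eta)$ fails in the model for some even $k<s$, although $T$ proves it. The other case contradicts the consistency of $T'$ in the same way.

*Claim 2. For every $k$, $T\vdash\varphi_k(\sigma,\eta)$ and $T'\vdash\varphi_k(\xi,\sigma)$.*

By symmetry it suffices to treat $T$. Suppose $M\models T$, and let $k$ be the least standard number for which $\varphi_k(\sigma,\eta)$ fails in $M$. Then $k$ is odd.

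Suppose $M$ has a non-calm level. The first one is nonstandard by Claim 1, so the $\eta_j$ come from a table of nonstandard level that never produces an odd position. But the variables of $\varphi_0,\dots,\varphi_k$ eventually reach their final values, and from then on the position is odd. This is a contradiction.

Suppose instead that all levels of $M$ are calm. Then $M\models\pi$. By the choice of $\pi$ and compactness, some $M'\models T'$ satisfies the same $\Sigma$-sentences as $M$. All levels of $M'$ are calm too, since this is a $\Pi$-sentence. Hence $\eta_j\leftrightarrow\sigma_j$ holds in $M$ and $\xi_j\leftrightarrow\sigma_j$ holds in $M'$. So $\varphi_k(\xi,\sigma)$ fails in $M'$, which is impossible for odd $k$. This proves Claim 2.

It follows that, for every $\varphi$,
$$T\vdash\varphi(\sigma,\eta)\iff T'\vdash\varphi(\xi,\sigma).$$
Taking $\varphi$ to be $x_i\to x_j$ shows that $\sigma_i\mapsto\xi_i$ is an order embedding. Given $j$, choose $i$ with $T\vdash\sigma_i\leftrightarrow\eta_j$. Then $T'\vdash\xi_i\leftrightarrow\sigma_j$, so the embedding is onto. ∎

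**Proof of Theorem B.** Here "computable" is unrelativized. Let $G$ be a universal $\Sigma_{n-1}$ predicate. In $I\Sigma_{n-1}$, induction holds for formulas bounded in $G$, and the $\Sigma_1(G)$ sentences are effectively equivalent to the $\Sigma_n$ sentences [HP, §I.2].

Let $T'$ be a consistent c.e. extension of EA refuting a true $\Pi_1$ sentence $\pi$. Repeat the preceding proof with three changes.

- On the side of $T$, the $\sigma_i$ and the sets fed to the tables refer to machines with oracle $G$.
- Use the base $\emptyset$ at every level, and witness $\neg\pi$ without an oracle. Calmness is then the same oracle-free predicate on both sides.
- Delete clause (a).

Claim 1 is unchanged. So is Claim 2 for models with a non-calm level, which include all models of $T'$. It remains to add a clause to $\eta_j$ for models of $T$ in which every level is calm. The oracle $G$ can test this $\Pi_1$ condition.

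In such a model there is a II-table into the non-odd positions at every level. A table of level $s+1$ restricts to one of level $s$: keep the sequences of subsets of $[0,s)$, and intersect the outputs with $[0,s)$. The restriction still avoids odd positions. These tables thus form an infinite, elementarily bounded, elementary tree.

By the usual proof of König's lemma in $I\Sigma_1$, the tree has a leftmost infinite path, computable from the halting problem and hence from $G$. The path assigns a possibly unbounded set $B(h)$ to every strictly increasing finite sequence $h$ of finite sets, monotonically in $h$. The added clause says that all levels are calm and $j\in B(h_t)$ for some $t$, where $h_t$ lists the distinct sets among $A_0,\dots,A_t$.

If the least standard $k$ with $\varphi_k(\sigma,\eta)$ false were odd, then for large $t$ a table on the path would produce an odd position on input $h_t$. So Claim 2 holds, and the proof concludes as before. ∎

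## 4. Three fixed-point constructions

Fix a theory $T$ with space $X$. The constructions in this section adapt the method of partially conservative sentences due to Guaspari, Solovay and Lindström (see [Li, Ch. 5]). Coding ideals as in Lemma 3(b) is a known device; compare [Sh2].

**Lemma 3.**

*(a) From computable sequences $d_k\in\Delta(T)$ and $a_k\in L(T)$ one can effectively find $a\in L(T)$ that agrees with $a_k$ on $d_k\setminus\bigcup_{j<k}d_j$, for every $k$.*

*(b) Every c.e. ideal $J$ of $\Delta(T)$ equals $\{\delta\in\Delta(T):\delta\subseteq q\}$ for some $q\in L(T)$.*

*Proof.* (a) Let $a$ say that, for some $k$ and $t$, the set $A_t$ contains $a_k$, $d_k$, and the complements of all $d_j$ with $j<k$. In a model of $d_k\setminus\bigcup_{j<k}d_j$, no other value of $k$, standard or not, can witness this.

(b) By the recursion theorem, let the even entries of $(\delta_r)$ list $J$, and let the odd entries list the members of $\Delta(T)$ contained in $q$. Here $q$ is obtained from (a) so that $\delta'_r=\delta_r\setminus\bigcup_{j<r}\delta_j$ is contained in $q$ for even $r$ and disjoint from $q$ for odd $r$.

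Then $\delta'_r=\emptyset$ for odd $r$. So each $\delta_r$ is covered by finitely many $\delta'_j$ with $j$ even. Hence it belongs to $J$ and is contained in $q$. ∎

**Lemma 4** (predecessors). *There is $w\in L(T)$ such that:*

1. *Below each $z\in w$ there is a greatest point $\rho(z)$ outside $w$.*
2. *The map $\rho:w\to X\setminus w$ is onto.*
3. *For each clopen $S$, the set $\rho^{-1}(S)$ belongs to $\Delta(T+w)$ and can be found effectively from $S$.*

*Proof.* Identify clopen sets with propositional formulas. We use a list $(S_r)$ specified below. Call $t$ a *signal* if $A_t$ omits $w$ and, for some $r\le t$, is $r$-consistent and satisfies $S_r$. Let $w$ say that there is a signal. Let $\widehat S$ say that there is a signal and that $A_t$ satisfies $S$ at the first signal $t$. Let $(S_r)$ list the $S$ with $T\vdash\neg\widehat S$.

Take a model whose point is $z\in w$. Let $t$ be its first signal, with corresponding $r$. Since $\widehat{S_r}$ holds if $r$ is standard, $r$ must be nonstandard. By $(*)$, $y=A_t\cap\omega$ is a point of $X\setminus w$ below $z$.

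Suppose $y'\le z$ is another point outside $w$, and $i\in y'$. The $\Sigma$-sentence "for some $u$, $i\in A_u$ and there is no signal $\le u$" holds at $y'$, hence at $z$. So $i\in y$. This proves (1), with $\rho(z)=y$. It also gives $\rho^{-1}(S)=\widehat S$, which proves (3).

By (3), $\rho$ is continuous, so its range is closed. Suppose a clopen $S$ misses the range. Then $\widehat S$ is refutable, so $S=S_r$ for a standard $r$. In a model of $T+S+\neg w$, every sufficiently large $t$ would be a signal, which is absurd. Thus $S\cap X\subseteq w$, proving (2). ∎

Every point lies above a point outside $w$. Since members of $\Delta(T)$ are downward closed, $X\setminus w$ is full.

**Lemma 5** (a clock). *Let $w$ be any element of $L(T)$ with $X\setminus w$ full. There is a computable sequence $X=c_0\supseteq c_1\supseteq\cdots$ in $L(T)$ such that each $c_j\setminus w$ is full, and each point of $c_{j+1}$ lies above a point of $c_j\setminus(w\cup c_{j+1})$.*

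*Proof.* Given $a=c_j$, define $b=c_{j+1}$ as follows. Let $(\delta_r)$ list the $\delta\in\Delta(T)$ with $\delta\cap b\subseteq w$. Let $b$ say:

> For some $r$ and $t$, $\delta_r$ is true, and some $r$-consistent subset of $A_t$ contains $a$ but omits $w$ and $b$.

Suppose $\delta_r\neq\emptyset$ for a standard $r$. Since $a\setminus w$ is full, there is a model of $T+\delta_r+a+\neg w$. It satisfies $\neg b$, by the definition of the list. But then $A_t$ itself witnesses $b$ for large $t$, a contradiction.

So $\delta_r=\emptyset$ for every standard $r$, which means that $b\setminus w$ is full. It also follows that, in any model of $T+b$, the witnessing $r$ is nonstandard. Then $(*)$ supplies the required lower point. In particular $b\subseteq a$. ∎

**Corollary 6.** *There are $v\in L(T)$ and a computable sequence of pairwise disjoint $e_k\in\Delta(T+v)$, each full in $X(T)$.*

*Proof.* Take $v=w$ from Lemma 4 and put $e_k=\rho^{-1}(c_k\setminus c_{k+1})$. A nonempty $\delta\in\Delta(T)$ meets $c_{k+1}$. Being downward closed, it meets $c_k\setminus(w\cup c_{k+1})$. Being upward closed, it then meets $e_k$, because $\rho$ is onto. ∎

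## 5. Every isomorphism is the identity on a cone

Let $\Phi:L(T)\to L(T')$ be an arbitrary isomorphism, and let $X,X'$ be the two spaces. We extract computable information about $\Phi$, using finitely many values of $\Phi$ and $\Phi^{-1}$ as parameters. The key is to code numbers as lengths of alternating chains, which every isomorphism must preserve.

**Lemma 7.** *Let $(d_n)$ be a computable sequence of pairwise disjoint members of $\Delta(T)$. There are uniformly c.e. sets $I_k\subseteq\Delta(T')$ such that*

- *if $n\le k$, then $\Phi(d_n)\in I_k$;*
- *if $n>k$, then $\Phi(d_n)$ is disjoint from $\bigcup I_k$.*

*Proof.* Apply Lemma 4 to $T'$, obtaining $w'$ and $\rho'$. Put $w=\Phi^{-1}(w')$ and $\rho=\Phi^{-1}\rho'\Phi$. These satisfy (1) and (2) of Lemma 4 in $X$, although we do not know that $\rho$ is computable.

Apply Lemma 5 to $T$ and $w$. Let $\mu(y)=\sup\{j:y\in c_j\}$, a monotone function on $X$. Let $\tilde c_j\in\Delta(T+w)$ say that $w$ holds and that $c_j$ is witnessed no later than $w$. Then
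$$\tilde c_{j+1}\subseteq\rho^{-1}(c_j)\subseteq\tilde c_j .$$
For the first inclusion, a point $z\in w\cap c_{j+1}$ lies above a point of $c_j\setminus w$, and that point is at most $\rho(z)$. For the second, if $\rho(z)\in c_j$, then the $\Sigma$-sentence "some $A_t$ contains $c_j$ and omits $w$" holds at $\rho(z)$, hence at $z$.

Put $Q_j=\tilde c_{3j}\setminus\tilde c_{3j+2}$, a computable sequence in $L(T)$. For $z\in w$, the inclusions give
$$\mu(\rho z)=3j\ \Longrightarrow\ z\in Q_j\ \Longrightarrow\ 3j-1\le\mu(\rho z)\le3j+1. \tag{i}$$
By Lemma 3(a), choose $p_0,p_1\subseteq w$ in $L(T)$ such that, for all $n$,
$$p_i\cap d_n=d_n\cap\bigcup\{Q_j:j\le n,\ j\equiv i \bmod 2\}.$$
An *$m$-chain* is a sequence $y_0\le\dots\le y_m$ with $y_l\in\rho(p_{l\bmod2})$ for all $l$. Note that $z\in d_n$ iff $\rho(z)\in d_n$.

*Every $m$-chain in $d_n$ has $m\le n$.* Each $y_l$ lies in $\rho(Q_{j_l})$ for some $j_l\le n$ with $j_l\equiv l\bmod2$. By (i) and the monotonicity of $\mu$, the $j_l$ are nondecreasing. Their parities alternate, so they strictly increase.

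*Every nonempty $\delta\in\Delta(T)$ inside $d_n$ contains an $n$-chain.* Start with a point of $\delta\cap c_{3n+1}$ and descend using Lemma 5. This gives $y_0\le\dots\le y_n$ in $\delta\setminus w$ with $\mu(y_l)=3l$. Since $\rho$ is onto, (i) shows that these points form an $n$-chain.

Now $\Phi(\rho(p_i))=\rho'(\Phi(p_i))$. This set is effectively closed: it is compact, and a clopen $S$ misses it iff $\rho'^{-1}(S)\cap\Phi(p_i)=\emptyset$, which is a c.e. condition. Hence the $\Phi$-images of the $m$-chains form an effectively closed subset of $(X')^{m+1}$, uniformly in $m$.

Let $I_k$ consist of the members of $\Delta(T')$ that contain the image of no $(k+1)$-chain. These sets are uniformly c.e., and the two facts about chains give the two required properties. ∎

Lemma 7 gives only upper bounds on $n$. Applying it to both $\Phi$ and $\Phi^{-1}$ gives exact information.

**Proposition 8.** *There is a c.e. relation $R$ on $\Sigma$-sentences such that*

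1. *$R(\sigma,\tau)$ holds whenever $\Phi(\sigma)=\tau$ in $L(T')$;*
2. *$R(\sigma,\tau)$ fails whenever $T\vdash\sigma$ and $T'\vdash\neg\tau$.*

*Proof.* Apply Corollary 6 to $T$, obtaining $u$ and nonempty disjoint $d_k\in\Delta(T+u)$. Apply it again to $T'+\Phi(u)$, obtaining $v\subseteq\Phi(u)$ and disjoint $e_k\in\Delta(T'+v)$, each full in $\Phi(u)$. By fullness,
$$D_k=d_k\cap\Phi^{-1}(e_k)\ne\emptyset .$$
We show that $D_k$ is effectively closed, uniformly in $k$.

Apply Lemma 7 to $\Phi:u\to\Phi(u)$ and $(d_n)$, obtaining sets $I_k$. Apply it to $\Phi^{-1}:v\to\Phi^{-1}(v)$ and $(e_n)$, obtaining sets $I'_k$. Put $I'_{-1}=\emptyset$. Let $J$ be the c.e. ideal of $\Delta(T'+v)$ generated by the sets
$$(\delta\cap v)\setminus(e_0\cup\dots\cup e_m),\qquad m\in\omega,\ \delta\in I_m .$$
Take $q$ for $J$ from Lemma 3(b). Then $\Phi^{-1}[J]$ consists of the members of $\Delta(T+\Phi^{-1}(v))$ contained in $\Phi^{-1}(q)$, so it is c.e.

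Let $z\in d_k\cap\Phi^{-1}(v)$. We have $\Phi(z)\in\bigcup I_m$ iff $m\ge k$. Therefore $z\notin\bigcup\Phi^{-1}[J]$ iff $\Phi(z)\in e_n$ for some $n\le k$. In that case, $z\notin\bigcup I'_{k-1}$ iff $n=k$. Hence
$$D_k=\bigl(d_k\cap\Phi^{-1}(v)\bigr)\setminus\Bigl(\bigcup\Phi^{-1}[J]\ \cup\ \bigcup I'_{k-1}\Bigr),$$
which is uniformly effectively closed.

By Lemma 3(a) in $T'+v$, choose $p\in L(T')$ agreeing with $\sigma_k$ on $e_k$ for every $k$. Define
$$R(\sigma,\sigma_k)\iff\sigma\cap D_k\subseteq\Phi^{-1}(p).$$
This relation is c.e. By the choice of $p$, it is equivalent to $\sigma\cap D_k\subseteq\Phi^{-1}(\sigma_k)$. Property (1) is immediate, and (2) holds because $D_k\ne\emptyset$. ∎

**Proposition 9.** *There is a false $\Sigma$-sentence $\beta$ such that $\Phi(z)=z$, as subsets of $\omega$, whenever neither $z$ nor $\Phi(z)$ satisfies $\beta$.*

*Proof.* Uniformly in a $\Sigma$-sentence $\tau$, define three $\Sigma$-sentences by the recursion theorem:

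- $\gamma_\tau$: some $\sigma$ with $R(\sigma,\alpha_\tau)$ is true;
- $\alpha_\tau$: $\tau$ is witnessed, no later than $\gamma_\tau$;
- $\beta_\tau$: $\gamma_\tau$ is witnessed, strictly before $\tau$.

Provably in $\mathsf E$, the sentences $\alpha_\tau$ and $\beta_\tau$ are incompatible, and $\tau\vee\gamma_\tau$ implies $\alpha_\tau\vee\beta_\tau$.

Each $\beta_\tau$ is false. Otherwise $\mathsf E$ would prove it and so refute $\alpha_\tau$. Also $\gamma_\tau$ would be true, so $R(\sigma,\alpha_\tau)$ would hold for some true, hence provable, $\sigma$. This contradicts Proposition 8(2). So the $\Sigma$-sentence $\beta'$ saying "some $\beta_\tau$ is true" is false.

Suppose neither $z$ nor $\Phi(z)$ satisfies $\beta'$, and let $\tau$ hold at $\Phi(z)$. Then $\alpha_\tau$ holds at $\Phi(z)$, so $\Phi^{-1}(\alpha_\tau)$ holds at $z$. By Proposition 8(1), $\gamma_\tau$ holds at $z$. Since $\beta_\tau$ fails at $z$, it follows that $\alpha_\tau$, and hence $\tau$, holds at $z$. Thus $\Phi(z)\subseteq z$.

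The same argument for $\Phi^{-1}$ gives a false $\beta''$ that yields the reverse inclusion. Take $\beta=\beta'\vee\beta''$. ∎

**Proof of Theorem A.** Proposition 2 gives (3)⇒(2), and (2)⇒(1) is trivial.

Soundness is an isomorphism invariant. If a theory is sound, the top of its lattice is join-irreducible, because a provable disjunction of $\Sigma$-sentences has a true, hence provable, disjunct. The theory $T+v$ of Corollary 6 has a join-reducible top, so it is unsound. By Proposition 2, every unsound theory has the same lattice as this one.

Now let $\Phi:L(T)\to L(T')$ be an isomorphism. If both theories are unsound, a true $\pi$ refuted by both gives (3) and the last assertion.

If both are sound, take $\beta$ from Proposition 9. It is the top of neither lattice. Hence sentences representing $\Phi(\beta)$ and $\Phi^{-1}(\beta)$ are unprovable in the respective theories, and so false. Let
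$$\pi=\neg\bigl(\beta\vee\Phi(\beta)\vee\Phi^{-1}(\beta)\bigr).$$
By Proposition 9, $\Phi$ fixes every point of $X$ satisfying $\pi$, and $\Phi^{-1}$ fixes every point of $X'$ satisfying $\pi$. So $X(T+\pi)=X(T'+\pi)$, which is (3). That $\Phi$ is the identity on this set is the last assertion. ∎

## 6. Proof of Corollary C

(1) Let $T$ precede $T'$ in the list. Then $T'$ proves $\Box_T\sigma\to\sigma$ for all $\Sigma_1$ sentences $\sigma$, where $\Box_T$ is the provability predicate. For the fragments, this follows from the fact that $I\Sigma_{n+1}$ proves uniform $\Pi_{n+3}$ reflection for $I\Sigma_n$, with EA in place of $I\Sigma_0$ [Le; HP, §I.4].

Suppose $\pi$ witnesses $T\approx T'$. The sentence $\Box_T\neg\pi\to\neg\pi$ is a Boolean combination of $\Sigma_1$ sentences, so $T+\pi$ proves it. Thus the true theory $T+\pi$ proves its own consistency, contradicting Gödel's theorem.

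(2) We argue for any $L(T)$, with oracles allowed. An interval $[a,b]$ with $a<b$ is isomorphic to $L(T+\neg a+b)$. If $b<1$, then $b$ is false and this theory is unsound. If $b=1$, then $\neg a$ is true and $T+\neg a\approx T$. Proposition 2 gives both assertions about intervals.

For an automorphism, take a sentence $w$ with $0<w<1$, for example from Lemma 4. It is false. Add a predicate $H$ with empty intended interpretation. Let $\theta(t)$ say that $w$ is witnessed exactly at time $t$ in the original enumeration. Put
$$T_1=T+\forall t\,\neg H(t),\qquad T_2=T+\forall t\,(H(t)\to\theta(t)).$$
Both are theories in our sense: $H$ has at most one element, and that element cannot be standard. They coincide over $\neg w$, so $L(T)\cong L(T_1)\cong L(T_2)$.

Substituting $\theta(t)\wedge\neg H(t)$ for $H(t)$ induces an involution of $L(T_2)$. It moves $\exists t\,H(t)$, because $T+w$ is consistent. ∎

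## 7. Proof of Theorem D

Use one predicate $G$, defined as the halting problem and given that intended interpretation. For a true, recursively axiomatized $T\supseteq I\Sigma_1$, the extension $T^+$ is a sound theory in the sense of §2. Its $\Sigma$-sentences are the $\Sigma_2$ sentences, and negation identifies $\mathcal P_{T^+}$ with $L(T^+)\setminus\{1\}$.

**Part (1).** Let $T$ precede $S$ in the list. Let $\Box^+\sigma$ be the $\Sigma_2$ sentence "$T\vdash\eta\to\sigma$ for some true $\Pi_1$ sentence $\eta$". By uniform reflection, $S\vdash\Box^+\sigma\to\sigma$ for every $\Sigma_2$ sentence $\sigma$.

If $\mathcal P_{T^+}\cong\mathcal P_{S^+}$, Theorem A gives a true $\Pi_2$ sentence $\pi$ with $T^++\pi\vdash\neg\Box^+\neg\pi$. Some true $\Pi_1$ sentence $\eta$ suffices for this proof. Then $T+\eta+\pi$ proves its own consistency, a contradiction.

It remains to recover $\mathcal P_{T^+}$ from the abstract lattice $\mathcal P_T$. View degrees as false $\Sigma_2$ sentences. Then $\mathcal P_{T^+}$ is the quotient of $\mathcal P_T$ by the ideal generated by the false $\Sigma_1$ sentences.

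Call $c$ *split* if it has a complement in $[0,b]$ for every $b\ge c$. False $\Sigma_1$ sentences are split in $\mathcal P_T$, and split elements remain split in the quotient.

No nonzero $c\in\mathcal P_{T^+}$ is split. To see this, let $b$ say: "for some $\Sigma_2$ sentence $e$, $T^+$ proves $b\to c\vee e$ and $\neg(c\wedge e)$". If $b$ were true, then $e$ would be true and hence provable, giving $c=0$. So $b$ is false, no such $e$ exists, and $c$ has no complement in $[0,b\vee c]$.

Thus $\mathcal P_{T^+}$ is the quotient of $\mathcal P_T$ by the ideal generated by its split elements. Hence $\mathcal P_T\cong\mathcal P_S$ implies $\mathcal P_{T^+}\cong\mathcal P_{S^+}$.

**Part (2).** A function is *honest* if it is monotone, is at least $2^x$, and has elementary graph. Its transfinite iterates are given by $g_0=g$ and
$$g_\beta(x)=\max\{g_\gamma(g_\gamma(x)):\gamma<\beta,\ N(\gamma)\le N(\beta)+x\},$$
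where $N$ counts the occurrences of $\omega$ in the hereditary Cantor normal form. Write $f\le_\alpha g$ if $f$ is obtained from $g$ by elementary operations and $\beta$-iteration for $\beta<\alpha$. The lattice $\mathcal H_\alpha$ consists of the $\le_\alpha$-degrees of honest functions.

We use these facts from [KSW], for honest $f$ and $g$:

- each $g_\beta$ is honest;
- join and meet are induced by $\max$ and $\min$;
- $f\le_\alpha g$ iff $f\le g_\beta$ pointwise for some $\beta<\alpha$ (the growth theorem).

We also use Parsons's theorem [P] in its standard relativized form: if $f,g$ are honest and $I\Sigma_1^+\vdash\mathrm{tot}(g)\to\mathrm{tot}(f)$, then $f$ is primitive recursive in $g$. Here $\mathrm{tot}$ expresses totality, using a bounded definition of the graph.

For an oracle-free bounded formula $\theta$, let $f^\theta(x)$ be the least $y\ge2^x$ such that $\forall x'\le x\,\exists y'\le y\,\theta(x',y')$. The total functions $f^\theta$ are exactly the honest functions. Every $\Pi_2$ sentence is equivalent in $I\Sigma_1$ to some $\mathrm{tot}(f^\theta)$. Below, $f$ and $g$ range over the $f^\theta$.

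Fix $\alpha\ge\omega^2$, and adjoin a top element $\infty$ to $\mathcal H_\alpha$. Define
$$\chi:L(I\Sigma_1^+)\to\mathcal H_\alpha\cup\{\infty\}$$
by sending $\neg\mathrm{tot}(f)$ to the degree of $f$ if $f$ is total, and to $\infty$ otherwise.

For honest $h$, the value $h_\omega(x)$ is at least the $x$-fold iterate of $h$ at $x$. So every unary function primitive recursive in an honest $g$ is bounded by the result of applying $h\mapsto h_\omega$ finitely many times to $g$. By Parsons's theorem, $\chi$ is therefore well defined and monotone. It is onto. It preserves joins and meets, since on both sides these are given by $\max$ and $\min$.

Let $T_\alpha$ extend $I\Sigma_1^+$ by $\mathrm{tot}(g)\to\mathrm{tot}(f)$ whenever, for some $\beta<\alpha$, we have $f(x)\le g_\beta(x)$ at every $x$ where $g_\beta(x)$ converges. This is a $\Sigma_2$ set of true axioms, so $T_\alpha$ is a sound theory in the sense of §2.

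The homomorphism $\chi$ respects the new axioms, so every prime filter of its range pulls back to a point of $X(T_\alpha)$. Hence $T_\alpha\vdash\sigma\to\tau$ implies $\chi(\sigma)\le\chi(\tau)$. The converse holds by the growth theorem. Therefore
$$L(T_\alpha)\cong\mathcal H_\alpha\cup\{\infty\}.$$

Suppose $\omega^2\le\alpha<\alpha'$ and $\mathcal H_\alpha\cong\mathcal H_{\alpha'}$. By Theorem A, there is an honest $h$ such that $\mathrm{tot}(h)$ witnesses $T_\alpha\approx T_{\alpha'}$. Since $T_{\alpha'}+\mathrm{tot}(h)$ proves $\mathrm{tot}(h_\alpha)$, so does $T_\alpha+\mathrm{tot}(h)$. Thus $h_\alpha\le h_\beta$ for some $\beta<\alpha$. But $h_\alpha(x)\ge h_\beta(h_\beta(x))>h_\beta(x)$ for large $x$, a contradiction.

**Part (3).** Each lattice in question is $L(U)\setminus\{1\}$ for a sound theory $U$, with the same oracle throughout. Apply the proof of Corollary C(2) and the last assertion of Theorem A. ∎

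## 8. Proof of Theorem E

Write $g^k$ for the $k$-fold iterate of $g$, and $2_n(x)$ for the $n$-fold iterate of $2^x$. In $\mathcal H$, the growth theorem says that $\deg f\le\deg g$ iff $f\le g^k$ for some $k$. A degree $\mathbf a<\mathbf b$ *cups* to $\mathbf b$ if $\mathbf a\vee\mathbf c=\mathbf b$ for some $\mathbf c<\mathbf b$. The relation $\deg f\ll\deg g$ means that one fixed $g^k$ eventually dominates every $f^m$.

We use the honest associates $h_e$ of Turing machines, as in [K] and [Sf, §3]. The relation $h_e(x)\le y$ is elementary in $e,x,y$, where undefined values count as $\infty$. Each total $h_e$ is honest, and each honest function is bounded by some $h_e$ of the same degree.

An infinite elementary set of *marks* determines the honest function
$$x\mapsto\max(2^x,\ \text{the least mark above }x).$$
In both constructions below, the marks up to $y$ can be found in time elementary in $y$.

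**Part (1).** Let $g\in\mathbf b$, and put $b_i=g^i(0)$ and $n_0=0$. Mark each $b_i$, and each number $h_e^j(b_i)<b_{i+1}$ with $e,j\le n_i$. Put $n_{i+1}=n_i+1$ if two consecutive marks $a<a'$ in $[b_i,b_{i+1}]$ satisfy $a'>2_{n_i}(a)$. Otherwise put $n_{i+1}=n_i$. The resulting honest function $f$ satisfies $f\le g$.

If the $n_i$ were bounded, there would be a $K$ with $b_{i+1}\le2_K(b_i)$ for large $i$. Since $g(x)\le b_{i+2}$ for $x\in[b_i,b_{i+1})$, this would give $\mathbf b=\mathbf 0$. So $n_i\to\infty$, and consequently $\deg f>\mathbf 0$.

Suppose $h=h_e$ is total and $g\le\max[f,h]^k$. Take $i$ with $n_i\ge e,k$. If $h^k(b_i)<b_{i+1}$, then all $h^j(b_i)$ with $j\le k$ are marks, so
$$\max[f,h]^k(b_i)=h^k(b_i)<g(b_i),$$
a contradiction. Hence $b_{i+1}\le h^k(b_i)$ for large $i$, and $g(x)\le h^{2k}(x)$ for large $x$.

Thus $\deg f\vee\mathbf c\ge\mathbf b$ implies $\mathbf c\ge\mathbf b$. Taking $\mathbf c=\mathbf 0$ shows also that $\deg f<\mathbf b$.

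**Part (2).** Mark $0$. Then run episodes, infinitely many for each pair $(e,k)$ with $k\ge1$. The pair has counters $n(e,k,j)$ for $j<k$. These start at $e+k$ and keep their values between episodes.

An episode has steps $j=0,\dots,k-1$. At step $j$, let $x$ be the last mark and let $n=n(e,k,j)$.

- If $h_e(x)\ge2_n(x)$, the step *succeeds*: mark $2_n(x)$, increase this counter by one, and continue.
- Otherwise mark $2_{n+x}(x)$ and end the episode.

Let $g$ be the resulting honest function. Each tower height is used only finitely often, so $g^2$ eventually dominates every $2_n$. Thus $\mathbf 0\ll\deg g$.

Suppose $\mathbf 0\ll\mathbf c\ll\deg g$. Choose $h=h_e\in\mathbf c$ eventually dominating every $2_n$. Choose $k\geq1$ such that $g^k$ eventually dominates every iterate of $h$.

For the pair $(e,k)$, a step that is reached infinitely often succeeds infinitely often. Otherwise its counter would settle at some $n$, and $h(x)<2_n(x)$ would hold for infinitely many $x$. By induction on $j$, infinitely many episodes succeed at all $k$ steps.

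At the starting mark $x$ of such an episode, $g^k(x)\le h^k(x)<h^{k+1}(x)$. This contradicts the choice of $k$. ∎
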